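\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
\newcommand{\xt}{\mathrm{xt}_{n+1}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{Scal}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\setcounter{tocdepth}{1}
\title{Scalar curvature via local extent on singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
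Veronelli recovered the scalar curvature of a smooth $n$-manifold from the
$(n+1)$-extent of small balls. We prove that his formula converges at almost
every point of every non-collapsed $\RCD(K,n)$ space, in particular of every
finite-dimensional Alexandrov space, and that it agrees with the formula based
on volumes. More precisely, at almost every point the ball of radius $r$
coincides, up to an error $o(r^3)$ on distances, with a ball of a smooth
Riemannian manifold. We also show that there is no rate of convergence, and
that the result fails on collapsed spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The scalar curvature of a smooth Riemannian manifold $(M,g)$ of dimension
$n\geq2$ can be read off from small balls in several ways. The classical one
uses volumes \cite{Gray}:
\begin{equation}\label{eq_vol}
\vol_g(B_\e(x))=\omega_n\e^n\Big(1-\frac{\scal_g(x)}{6(n+2)}\e^2+o(\e^2)\Big).
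\end{equation}
Another one uses only distances. Following Grove and Markvorsen \cite{GM}, the
$q$-\emph{extent} of a metric space $Y$ is
\[
\mathrm{xt}_q(Y)=\binom q2^{-1}\sup_{y_1,\dots,y_q\in Y}\ \sum_{i<j}d(y_i,y_j).
\]
For the unit ball of $\R^n$ and $q=n+1$ it equals $\ell_n=\sqrt{2(n+1)/n}$, the
side of an inscribed regular simplex. The main theorem of \cite{Ve} states that
\begin{equation}\label{eq_ver}
\xt(\bar B_\e(x))=\ell_n\e\Big(1-\frac{\scal_g(x)}{12n^2}\e^2+O(\e^3)\Big).
\end{equation}
Veronelli therefore proposed to define the scalar curvature of a metric space
as the limit, for $\e\to0$, of
\[
S_\e(x)=\frac{12n^2}{\e^2}\Big(1-\frac{\xt(\bar B_\e(x))}{\ell_n\e}\Big).
\]
On $n$-dimensional Alexandrov spaces of curvature at least $k$ he observed that
the lower limit is at least $n(n-1)k$. He proved that the limit exists almost
everywhere when such a space is a surface. That proof realizes the surface
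locally as a convex surface, a tool which is not available in higher dimension.

We show that the limit exists in every dimension, and that a lower bound on the
Ricci curvature is enough. Recall that an $\RCD(K,n)$ space is
\emph{non-collapsed} if its reference measure is the Hausdorff measure $\HH^n$
\cite{DPG}.

\begin{theorem}\label{th_main}
Let $(X,d,\HH^n)$ be an $\RCD(K,n)$ space, $n\geq2$. For $\HH^n$-a.e.\ $x\in X$
there is a real number $\scal_d(x)\geq nK$ such that, as $\e\to0$,
\begin{align*}
\xt(\bar B_\e(x))&=\ell_n\e\Big(1-\frac{\scal_d(x)}{12n^2}\e^2+o(\e^2)\Big),\\
\HH^n(B_\e(x))&=\omega_n\e^n\Big(1-\frac{\scal_d(x)}{6(n+2)}\e^2+o(\e^2)\Big).
\end{align*}
\end{theorem}

This applies to all non-collapsed Ricci limit spaces. By \cite{Pet,ZZ} it also
applies to Alexandrov spaces.

\begin{corollary}
On an Alexandrov space of dimension $n\geq2$ with curvature bounded below,
$\lim_{\e\to0}S_\e(x)$ exists and is finite for $\HH^n$-a.e.\ $x$.
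\end{corollary}

Theorem \ref{th_main} is a consequence of the following analogue, for metric
spaces, of Alexandrov's theorem on the second derivatives of convex functions.

\begin{theorem}\label{th_second}
Let $(X,d,\HH^n)$ be an $\RCD(K,n)$ space, $n\geq2$. For $\HH^n$-a.e.\ $x\in X$
there are a smooth Riemannian metric $g$ near $0\in\R^n$ and, for all small
$r$, injective maps $v_r:B_r(x)\to\R^n$ such that $v_r(x)=0$,
$v_r(B_r(x))\supset B^g_{r/2}(0)$ and
\begin{equation}\label{eq_second}
\sup_{y,z\in B_r(x)}\big|d(y,z)-d_g(v_r(y),v_r(z))\big|=o(r^3).
\end{equation}
The curvature tensor of $g$ at $0$ is determined by $(X,d,x)$ up to a linear
isometry, and it satisfies $\ric_g(0)\geq Kg(0)$.
\end{theorem}

For a Lipschitz map $u=(u^1,\dots,u^l)$, let
$G_u=(\langle\nabla u^i,\nabla u^j\rangle)_{ij}$ be its Gram matrix. The proof
of Theorem \ref{th_second} has two parts.
\begin{itemize}
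\item If $u$ is harmonic, then $G_u$ has a second order Taylor expansion in the
$L^1$ sense at almost every point where it is invertible; see Lemma
\ref{lem_taylor}. In $\R^n$, such expansions go back to Calder\'on and Zygmund
\cite{CZ}. We replace their singular integrals by an obstacle decomposition, an
idea used by Ouyang, Spector and Stockdale \cite{OSS} for Riesz transforms.
\item An $L^1$ error on $G_u$ must then be turned into a uniform error on
distances. The almost splitting theorem \cite{CC,BNS} does this qualitatively,
but here even a logarithmic loss would destroy \eqref{eq_second}. We prove the
following linear estimate.
\end{itemize}

\begin{theorem}\label{th_linear}
There are positive constants $\Lambda,\delta_0,C$, depending only on $n\geq 2$,
with the following property. Let $0<\delta\leq\delta_0$, let $(X,d,\HH^n)$ be an
$\RCD(-\delta,n)$ space, and let $u:B_\Lambda(p)\to\R^n$ be harmonic, with
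$u(p)=0$ and $\fint_{B_\Lambda(p)}|G_u-I|\,d\HH^n\leq\delta$. Then $u$ is
injective on $B_1(p)$, the set $u(B_1(p))$ contains the ball of radius
$1-C\delta$ about $0$, and
\[
\big|\,|u(y)-u(z)|-d(y,z)\big|\leq C\delta\qquad\text{for all }y,z\in B_1(p).
\]
\end{theorem}

Dilations of $\R^n$ show that the order $\delta$ is optimal.

Theorem \ref{th_main} cannot hold at every point, as the tip of a cone shows.
One may still hope for a quantitative remainder as in \eqref{eq_ver}, or for the
same result on all $\RCD(K,N)$ spaces of essential dimension $n$. Both are false.

\begin{theorem}\label{th_sharp}
\begin{enumerate}
\item[(i)] Let $n\geq2$ and let $\omega(\e)>0$ tend to $0$ as $\e\to0$. There is
a $C^2$ Riemannian metric on the torus $\T^n$ such that
$\limsup_{\e\to0}|S_\e(x)-\scal_d(x)|/\omega(\e)=\infty$ for a.e.\ $x$.
\item[(ii)] Let $N>n\geq3$. There are a $C^1$ Riemannian metric on $\T^n$ and a
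measure with positive $C^1$ density, defining an $\RCD(K,N)$ space for some $K$,
such that $\liminf_{\e\to0}S_\e(x)=-\infty$ for a.e.\ $x$.
\end{enumerate}
\end{theorem}

We do not decide the case of collapsed spaces of essential dimension two. Nor do
we study the weak convergence of the measures $S_\e\HH^n$, which is considered
for surfaces in \cite{Ve}, following \cite{KLP}.

Earlier work on curvature in this generality is of a different nature. On
Alexandrov spaces the metric tensor is known to be of bounded variation in
suitable charts \cite{OS,Per}. Gigli \cite{Gi1,Gi2} defined a measure-valued
Ricci tensor and a distributional Riemann tensor on $\RCD$ spaces. Lebedeva and
Petrunin \cite{LP} constructed a measure-valued curvature tensor on smoothable
Alexandrov spaces, and Hu, Huang and Liu \cite{HHL} studied weak limits of
scalar curvature measures on non-collapsed Ricci limits. Flaim, Hupp and Sturm
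\cite{FHS} proved the expected lower bound for a scalar curvature defined by
Gaussian volumes on non-collapsed $\RCD$ spaces. The closest work in technique
is the construction of bi-Lipschitz charts at regular points in \cite{OAI},
which also exploits the positivity of the matrix-valued Bochner measure of a
harmonic chart. To our knowledge, neither the pointwise expansions above nor the
linear estimate were known.

Section \ref{sect_prel} lists the facts that we quote. Theorem \ref{th_linear}
is proved in Section \ref{sect_linear}, Theorems \ref{th_second} and
\ref{th_main} in Section \ref{sect_main}, and Theorem \ref{th_sharp} in Section
\ref{sect_sharp}.

\section{Harmonic coordinates on non-collapsed spaces}\label{sect_prel}

Let $(X,d,\m)$ be an $\RCD(K,n)$ space with $\m=\HH^n$. Inequalities for the
Laplacian $\Delta$ of $X$ are meant in the weak sense. We write $\Delta_0$ for
the Euclidean Laplacian and $\BB_t(a)$ for Euclidean balls, with
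$\BB_t=\BB_t(0)$. Repeated indices are summed.

\smallskip
(A) \emph{Elliptic estimates.} The Bishop and Bishop--Gromov inequalities hold,
almost every point is regular, and the cotangent module has rank $n$ \cite{DPG}.
A local $(1,1)$-Poincar\'e inequality holds \cite{Ra}. Hence we have Lebesgue's
differentiation theorem, the local Sobolev inequality with exponent $n/(n-1)$,
and Moser's estimates \cite{HK,BM}. The latter say that, for $h\geq0$ in
$W^{1,2}_{loc}$ of a fixed multiple of a ball $B_r$ and for constants
$A,\lambda\geq0$,
\begin{align}
\Delta h\geq-Ah\quad&\Longrightarrow\quad
 \sup_{B_r}h\leq C\fint_{B_{2r}}h\,d\m,\label{eq_sub}\\
\Delta h\leq\lambda\quad&\Longrightarrow\quad
 \Big(\fint_{B_r}h^q\,d\m\Big)^{1/q}\leq C\Big(\inf_{B_r}h+\lambda r^2\Big).
 \label{eq_super}
\end{align}
In \eqref{eq_sub} the multiple is $2$. The supremum and infimum are essential,
$q=q(n)>1$, and $C$ depends on $n$ and on bounds for $|K|r^2$ and $Ar^2$.

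\smallskip
(B) \emph{Second order calculus} \cite{Ji,Gi1}. If $\Delta F\in L^\infty_{loc}$,
then $F$ is locally Lipschitz, $\hess F\in L^2_{loc}$, and
$|\nabla F|\in W^{1,2}_{loc}$ with $|\nabla|\nabla F||\leq|\hess F|$. The usual
chain rules hold. If $u$ is harmonic, then $G_u\in W^{1,2}_{loc}$, and for
smooth $\varphi$ and constant $\xi$
\begin{equation}\label{eq_bochner}
\Delta(\varphi\circ u)=G_u^{ij}\,(\partial_{ij}\varphi)\circ u,\qquad
\Delta G_u(\xi,\xi)\geq2K\,G_u(\xi,\xi).
\end{equation}

\smallskip
(C) \emph{Splitting maps.} If $p$ is regular, there are harmonic maps
$u_r:B_r(p)\to\R^n$ with $\fint_{B_r(p)}|G_{u_r}-I|\,d\m\to0$ as $r\to0$
\cite{CC,BNS}. Moreover, there are $\Lambda_0\geq100$ and $\delta_1>0$,
depending only on $n$, such that the following holds at any point $p$. Suppose
that $K\geq-\delta_1$ and that $u:B_{\Lambda_0}(p)\to\R^n$ is harmonic, with
$u(p)=0$ and $\fint|G_u-I|\,d\m\leq\delta_1$. Then $u$ maps $B_{10}(p)$
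homeomorphically onto an open set containing $\BB_9$, and
\begin{equation}\label{eq_holder}
d(y,z)\leq C(n)\,|u(y)-u(z)|^{1/2}\qquad\text{for }y,z\in B_{10}(p).
\end{equation}
This is a weak form of the canonical Reifenberg theorem of \cite{CJN}. For
$\RCD$ spaces see \cite[Section 3]{BNS} and \cite{HP}, and also
\cite[Section 2]{OAI}.

\smallskip
(D) \emph{Coarea formula.} For a Lipschitz map $v$ with values in $\R^l$,
$l\leq n$, and a Borel function $\varphi\geq0$,
\[
\int\varphi\sqrt{\det G_v}\,d\m
=\int_{\R^l}\int_{v^{-1}(c)}\varphi\,d\HH^{n-l}\,dc .
\]
This is the formula of \cite{AK} for rectifiable spaces. To identify the
Jacobian, recall that $X$ is covered, up to a null set, by Borel sets which are
$(1+\eta)$-bi-Lipschitz to subsets of $\R^n$, for any $\eta>0$ \cite{MN}, and
that $|\nabla f|$ is a.e.\ the pointwise Lipschitz constant of a Lipschitz
function $f$ \cite{Ch}.

\section{Proof of the linear estimate}\label{sect_linear}

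In this section $C$ depends only on $n$, and $\delta$ is small in terms of $n$.
Put $\Lambda=2\Lambda_0$. For a unit vector $\xi$, the function
$h=(G_u(\xi,\xi)-1)_++\delta$ satisfies $\Delta h\geq-2h$ by
\eqref{eq_bochner}. So $G_u\leq(1+C\delta)I$ on $B_{\Lambda_0}(p)$ by
\eqref{eq_sub}. After dividing $u$ by $1+C\delta$ and replacing $\delta$ by a
multiple, we may assume that $G:=G_u\leq I$ on $B_{\Lambda_0}(p)$. Then $u$ is
$1$-Lipschitz on $B_{10}(p)$, and (C) applies. Thus Theorem \ref{th_linear}
reduces to the inequality
\begin{equation}\label{eq_goal}
d(u^{-1}(a),u^{-1}(a^*))\leq|a-a^*|+C\delta\qquad\text{for }a,a^*\in\BB_1,
\end{equation}
where $u^{-1}$ is the inverse of $u|_{B_{10}(p)}$.

We use $u$ to identify $B_{10}(p)$ with its image, and we call $\mu$ the image
of $\m$. Set
\[
k=I-G,\qquad\kappa=\tr k,\qquad f=\kappa+\delta,\qquad\sigma=f^2\mu,\qquad
J=\sqrt{\det G}.
\]
Then $0\leq k\leq I$ and $\int f\,d\mu\leq C\delta$. By (D) and Taylor's
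formula,
\begin{equation}\label{eq_J}
J\mu=dx,\qquad|J-1+\tfrac12\kappa|\leq C\kappa^2.
\end{equation}
In particular $dx\leq\mu\leq dx+C\kappa\mu$. The measure $\sigma$ will bound all
the non-linear errors.

For a field $\Psi$ of symmetric matrices and a vector field $V$ on $\R^n$, let
\[
\mathcal L(\Psi,V)=\Delta_0\Psi+\tfrac12(\dv V)I-DV.
\]

\begin{lemma}\label{lem_basic}
If $\Psi\geq0$ and $V$ are smooth and compactly supported in $\BB_9$, then
\[
\int\langle k,\mathcal L(\Psi,V)\rangle\,d\mu\leq
C\delta\int|\Psi|\,dx+C\int\big(|\Psi|+|D^2\Psi|+|DV|\big)\,d\sigma.
\]
\end{lemma}

\begin{proof}
Since $u$ is harmonic, $\int G^{ij}\partial_jV^i\,d\mu=0$. Since $J\mu=dx$, also
$\int J\dv V\,d\mu=0$. Subtracting and using \eqref{eq_J}, we get
\[
\Big|\int\langle k,\tfrac12(\dv V)I-DV\rangle\,d\mu\Big|\leq C\int|DV|\,d\sigma.
\]
Next, by \eqref{eq_bochner} and $\int\Delta(\varphi\circ u)\,d\m=0$, the
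matrix-valued distribution
\[
\varphi\longmapsto\int\big(2\delta\varphi\,I-(G^{ij}\partial_{ij}\varphi)\,k\big)\,d\mu
\]
is positive semidefinite on test functions $\varphi\geq0$. It is therefore a
positive semidefinite matrix-valued measure, and its pairing with $\Psi$ is
non-negative. As $G^{ij}\partial_{ij}=\Delta_0-k^{ij}\partial_{ij}$, this gives
\[
\int\langle k,\Delta_0\Psi\rangle\,d\mu\leq
2\delta\int\tr\Psi\,d\mu+C\int|D^2\Psi|\,d\sigma.
\]
Add the two estimates, and use $\delta\mu\leq\delta\,dx+C\sigma$.
\end{proof}

We now choose the test fields. They are related to the radial fields used in
monotonicity formulas.

\begin{lemma}\label{lem_test}
Let $P$ be an orthogonal projection of $\R^n$ of rank $j$. Let $0<b\leq j/2$,
$0<s\leq1$ and $a\in\BB_3$, and put
\[
x'=P(x-a),\qquad w=|x'|^2+s^2,\qquad H=(j-2b)w^{-b}+2bs^2w^{-b-1}.
\]
If $\chi\in C_c^\infty(\BB_4)$, $\chi\geq0$ and $\|\chi\|_{C^2}\leq C$, then
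\begin{multline*}
\int\chi H\,\big\langle k,\,I-P+(\tfrac j2-b)I\big\rangle\,d\mu\\
\leq C\delta+C\int_{\supp D\chi}w^{\frac12-b}f\,d\mu+C\int_{\supp\chi}w^{-b}\,d\sigma.
\end{multline*}
\end{lemma}

\begin{proof}
Let $N$ be a smooth function with $\nabla N=w^{-b}x'$. Then $\Delta_0N=H$, and
$w^{1-b}-2(1-b)N$ is constant. Put
\[
\Psi=w^{-b}\big(x'\otimes x'+\tfrac12s^2I\big)\geq0,\qquad V_0=Nx',\qquad
V=\Delta_0V_0=(H+2w^{-b})x'.
\]
We have $DV_0=NP+w^{-b}x'\otimes x'$ and
$\dv V_0=jN+w^{1-b}-s^2w^{-b}$. Hence, up to a constant matrix,
\[
\Psi+\tfrac12(\dv V_0)I-DV_0=N\big(I-P+(\tfrac j2-b)I\big).
\]
Applying $\Delta_0$ gives $\mathcal L(\Psi,V)=H\,(I-P+(\frac j2-b)I)$. On $\BB_4$,
\[
|\Psi|\leq Cw^{1-b},\qquad|D\Psi|+|V|\leq Cw^{\frac12-b},\qquad
|D^2\Psi|+|DV|\leq Cw^{-b}.
\]
Moreover $w\leq C$ on $\BB_4$, and $\int_{\BB_4}w^{1-b}\,dx\leq C$ because
$2b\leq j$. The claim follows from Lemma \ref{lem_basic} applied to
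$(\chi\Psi,\chi V)$.
\end{proof}

To control $\sigma$ we need a gain of integrability. Set
\[
\theta(a,t)=t^{-n}\int_{\BB_t(a)}f\,d\mu,\qquad
\gamma=\frac{2n-1}{2n-2},\qquad\alpha=\frac1{4n}.
\]
Note that $1<\gamma<2$ and $(1-2\alpha)\gamma>1$.

\begin{lemma}\label{lem_reverse}
If $a\in\BB_3$, $t\leq1$ and $\theta(a,2t)\leq1$, then
$\sigma(\BB_t(a))\leq Ct^n\theta(a,2t)^\gamma$.
\end{lemma}

\begin{proof}
By \eqref{eq_bochner}, $\Delta f\leq2n\delta\leq2nf$. Let
$\beta=1-\frac1{2n}$, and let $\varphi\in C_c^\infty(\BB_{2t}(a))$ be a cut-off
function equal to $1$ on $\BB_t(a)$, with $|D\varphi|\leq C/t$. Since $G\leq I$,
its gradient on $X$ is also at most $C/t$. Testing with $\varphi^2f^{\beta-1}$
and using Young's inequality,
\[
\int\varphi^2f^{\beta-2}|\nabla f|^2\,d\mu\leq Ct^{-2}\int_{\BB_{2t}(a)}f^\beta\,d\mu .
\]
By the Cauchy--Schwarz inequality,
$\int|\nabla(\varphi f^\beta)|\,d\mu\leq Ct^{-1}\int_{\BB_{2t}(a)}f^\beta\,d\mu$.
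We apply the Sobolev inequality of $X$ to $\varphi f^\beta$. Its constant is
dimensional, because $\m(B_{10}(p))\geq|\BB_9|$. Since $\gamma=\beta n/(n-1)$ and
$\mu(\BB_{2t}(a))\leq Ct^n(1+\theta(a,2t))\leq Ct^n$, H\"older's inequality gives
\[
\Big(\int_{\BB_t(a)}f^\gamma\,d\mu\Big)^{\frac{n-1}n}\leq
Ct^{-1}\int_{\BB_{2t}(a)}f^\beta\,d\mu\leq Ct^{n-1}\theta(a,2t)^\beta.
\]
Finally $f^2\leq Cf^\gamma$, since $f$ is bounded.
\end{proof}

\begin{lemma}\label{lem_morrey}
For $a\in\BB_3$ and dyadic $t\in[\delta^2,1]$,
\[
\theta(a,t)\leq C\delta t^{-\alpha},\qquad
\sigma(\BB_t(a))\leq Ct^n(\delta t^{-\alpha})^\gamma.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem_reverse}, it suffices to prove
$\theta(a,t)\leq A\delta t^{-\alpha}$ for dyadic $t\in[\delta^2,2]$, with
$A=A(n)$. For $t=1,2$ this holds when $A$ is large. Let
$s\in[\delta^2,\frac12]$ be dyadic, and suppose that it holds for all dyadic
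$t\in[2s,2]$. For these $t$ we have
$\theta(a,t)\leq A\delta^{1-2\alpha}\leq1$.

Apply Lemma \ref{lem_test} with $P=I$ and $b=(n-\alpha)/2$, taking $\chi$ equal
to $1$ on $\BB_{1/2}(a)$ and supported in $\BB_1(a)$. The integrand on the left
is at least $\frac12\alpha^2\chi w^{-b}\kappa$, and $w\geq\frac14$ on
$\supp D\chi$. Also $f\mu\leq\delta\,dx+C\kappa\mu$. Summing over dyadic $t$ and
using Lemma \ref{lem_reverse}, we get
\begin{align*}
s^\alpha\theta(a,s)&\leq C\delta+C\sum_{s\leq t\leq1}t^{\alpha-n}\sigma(\BB_t(a))
\leq C\delta+C\sum_{s\leq t\leq1}t^\alpha(A\delta t^{-\alpha})^\gamma\\
&\leq C_0\delta\big(1+A^\gamma\delta^{(1-2\alpha)(\gamma-1)}\big),
\end{align*}
with $C_0$ independent of $A$. Choosing first $A\geq2C_0$ and then $\delta_0$
small closes the induction.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_linear})]
We prove \eqref{eq_goal}. After a rotation, $a^*=a+Le_1$ with $0\leq L\leq2$.
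Let $s\in[\delta^2,2\delta^2)$ be dyadic, let $P$ be the projection onto
$e_1^\perp$, and put $j=n-1$, $b=j/2$. For dyadic $t\in[s,1]$, the set
$U_t=\{x\in\BB_3:|x'|\leq t\}$ is covered by $C/t$ balls of radius $t$ centered
in $\BB_3$. So Lemma \ref{lem_morrey} gives
\[
\int_{U_t}f\,d\mu\leq C\delta t^{j-\alpha},\qquad
\sigma(U_t)\leq Ct^j(\delta t^{-\alpha})^\gamma.
\]
Summing over these $t$, and using $\int f\,d\mu\leq C\delta$ outside $U_1$, we
obtain
\begin{equation}\label{eq_errors}
\int_{\BB_3}w^{\frac12-b}f\,d\mu\leq C\delta,\qquad
\int_{\BB_3}w^{-b}\,d\sigma\leq C\delta+C(\delta s^{-\alpha})^\gamma\leq C\delta.
\end{equation}
The last step uses $(1-2\alpha)\gamma>1$.

For $c\perp e_1$ let $I_c$ be the segment from $a+c$ to $a^*+c$, and let
$T=\bigcup_{|c|\leq s}I_c\subset\BB_2$. On $T$ both $H$ and $w^{-b}$ are at
least $s^{-j}/C$. Apply Lemma \ref{lem_test} with $\chi$ equal to $1$ on $\BB_2$
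and supported in $\BB_3$. Together with \eqref{eq_errors}, it yields
\begin{equation}\label{eq_tube}
\int_T(k^{11}+\kappa^2)\,d\mu\leq C\delta s^j.
\end{equation}
The Jacobian of $u'=(u^2,\dots,u^n)$ satisfies
\[
\sqrt{\det G_{u'}}\leq1-\tfrac12(\kappa-k^{11})+C\kappa^2
\leq J+\tfrac12k^{11}+C\kappa^2.
\]
Hence, by (D), \eqref{eq_J} and \eqref{eq_tube},
\[
\int_{|c|\leq s}\HH^1(u^{-1}(I_c))\,dc=\int_T\sqrt{\det G_{u'}}\,d\mu
\leq\omega_js^j(L+C\delta).
\]
So $\HH^1(u^{-1}(I_c))\leq L+C\delta$ for some $c$ with $|c|\leq s$. This set is
connected, and therefore $d(u^{-1}(a+c),u^{-1}(a^*+c))\leq L+C\delta$. By
\eqref{eq_holder}, these two points are within $Cs^{1/2}\leq C\delta$ of
$u^{-1}(a)$ and $u^{-1}(a^*)$, respectively.
\end{proof}

\section{Proof of the metric characterization}\label{sect_main}

Given a point $x$, we write $h=o_q(r^j)$ if
$(\fint_{B_r(x)}|h|^q\,d\m)^{1/q}=o(r^j)$ as $r\to0$. From now on, constants may
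depend on $X$ and $x$.

\begin{lemma}\label{lem_taylor}
Let $u:\Omega\to\R^n$ be harmonic on an open set $\Omega\subset X$, and let
$E=\{\det G_u>0\}$. Let $f\in W^{1,2}_{loc}(\Omega)$ satisfy $\Delta f\leq0$.
For a.e.\ $x\in E$ there is a polynomial $Q$ of degree at most two such that
$f-Q\circ u=o_1(r^2)$.
\end{lemma}

\begin{proof}
We first prove the conclusion for a function $F$ with bounded Laplacian, in
place of $f$. For a polynomial $Q$ of degree at most two, let
$F_Q=F-Q\circ u$. Then
\begin{align*}
dF_Q&=dF-(\partial_iQ\circ u)\,du^i,\\
\hess F_Q&=\hess F-(\partial_iQ\circ u)\hess u^i-\partial_{ij}Q\,du^i\otimes du^j.
\end{align*}
Thus $|\nabla F_Q|^2$ and $|\hess F_Q|^2$ are polynomials in the coefficients of
$Q$, whose own coefficients are finitely many $L^1_{loc}$ functions. On $E$ the
$du^i$ form a basis of the cotangent module, and $\hess F$ is symmetric. So for
a.e.\ $x\in E$ we can choose $Q$ such that $F_Q$, $|\nabla F_Q|^2$ and
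$|\hess F_Q|^2$ vanish at $x$. If $x$ is a Lebesgue point of those finitely many
functions, then $|\nabla F_Q|$ and $|\hess F_Q|$ are $o_2(1)$.

Summing the Poincar\'e inequality over dyadic balls shows that, for $j\geq0$,
\[
\psi=o_1(1)\ \text{ and }\ |\nabla\psi|=o_1(r^j)\quad\Longrightarrow\quad
\psi=o_1(r^{j+1}).
\]
Applying this first to $|\nabla F_Q|$ and then to $F_Q$ gives $F_Q=o_1(r^2)$.

Now consider $f$. Fix small concentric balls $B'\Subset B\Subset\Omega$ and
$\lambda>0$. Let $F$ minimize the convex functional
\[
\int_B\Big(\tfrac12|\nabla F|^2+\lambda(f-F)_+\Big)\,d\m
\quad\text{on }f+W^{1,2}_0(B),
\]
and put $h=f-F$. Comparison with $f$ gives
$\|\nabla F\|_{L^2(B)}\leq\|\nabla f\|_{L^2(B)}$. The Euler--Lagrange equation is
$\Delta F=-\lambda\tau$, where $0\leq\tau\leq1$, $\tau=1$ on $\{h>0\}$ and
$\tau=0$ on $\{h<0\}$. So $\Delta h\leq\lambda\tau$, and testing with the
negative part of $h$ shows that $h\geq0$. Testing the equation for $F$ with a
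cut-off function $\varphi$ equal to $1$ on $B'$, we get
\[
\lambda\,\m(B'\cap\{h>0\})\leq\int\langle\nabla F,\nabla\varphi\rangle\,d\m\leq C,
\]
with $C$ independent of $\lambda$.

Let $x$ be a density point of $\{h=0\}$. By \eqref{eq_super} and H\"older's
inequality,
\[
\fint_{B_r(x)}h\,d\m\leq C\lambda r^2
\Big(\frac{\m(B_r(x)\cap\{h>0\})}{\m(B_r(x))}\Big)^{1-1/q}=o(r^2).
\]
The first part of the proof applies to $F$. So the conclusion holds for
$f=F+h$ on $E\cap B'$, outside a set of measure at most $C/\lambda$. Let
$\lambda\to\infty$.
\end{proof}

\begin{lemma}\label{lem_chart}
For a.e.\ $x\in X$ there is a smooth metric $g$ near $0\in\R^n$ with
\begin{equation}\label{eq_g}
g(a)=I+O(|a|^2),\qquad\Delta_0g^{ij}(0)=2\ric_g^{ij}(0),
\end{equation}
and there are, for small $r$, uniformly Lipschitz harmonic maps
$v:B_r(x)\to\R^n$, depending on $r$, such that $v(x)=0$ and
\begin{equation}\label{eq_chart}
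\fint_{B_r(x)}|G_v-g^{-1}\circ v|\,d\m=o(r^2).
\end{equation}
\end{lemma}

\begin{proof}
By (C) and Lebesgue's density theorem, it suffices to consider a.e.\ point of
$\{\det G>0\}$, where $G=G_u$ and $u$ is a fixed harmonic map to $\R^n$. For a
unit vector $\xi$, \eqref{eq_bochner} shows that $-G(\xi,\xi)-|K||u|^2$ is
superharmonic. By Lemma \ref{lem_taylor} and polarization, at almost every such
point $x$
\begin{equation}\label{eq_GQ}
G-Q\circ u=o_1(r^2),
\end{equation}
where $Q$ is a symmetric matrix of polynomials and $Q(u(x))=G(x)>0$. After an
affine change of $u$, we have $u(x)=0$ and $Q(0)=I$. As both terms in
\eqref{eq_GQ} are locally bounded, also $G-Q\circ u=o_2(r)$.

Let $g_0=Q^{-1}$. We claim that the coordinates $a^i$ of $\R^n$ satisfy
\begin{equation}\label{eq_gauge}
\Delta_{g_0}a^i=O(|a|^2).
\end{equation}
Let $\varphi\in C_c^\infty(\BB_{1/2})$ and $\varphi_r=\varphi(\cdot/r)$. By
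Theorem \ref{th_linear}, for small $r$ the map $u$ is injective on $B_r(x)$, its
image contains $\BB_{r/2}$, and $\varphi_r\circ u$ has compact support in
$B_r(x)$. Since $u$ is harmonic,
\[
\int_{B_r(x)}G^{ij}\,(\partial_j\varphi_r)\circ u\,d\m=0.
\]
By \eqref{eq_GQ}, $G=\sqrt{\det G}\,(\sqrt{\det g_0}\,Q)\circ u+o_1(r^2)$. So (D)
gives
\[
-\int\varphi_r\,(\Delta_{g_0}a^i)\sqrt{\det g_0}\,da
=\int\sqrt{\det g_0}\,Q^{ij}\partial_j\varphi_r\,da=o(r^{n+1}).
\]
As $\varphi$ is arbitrary, \eqref{eq_gauge} follows.

Let $\Gamma^l_{ij}$ be the Christoffel symbols of $g_0$ at $0$. By
\eqref{eq_gauge}, $\sum_i\Gamma^l_{ii}=0$. Define
\[
\Theta^l(a)=a^l+\tfrac12\Gamma^l_{ij}a^ia^j+|a|^2\zeta^l(a),
\]
where the linear forms $\zeta^l$ are chosen so that
$Q^{ij}\partial_{ij}\Theta^l=O(|a|^2)$. This is possible because
$\Delta_0(|a|^2\zeta^l)=(2n+4)\zeta^l$. Let $g=\Theta_*g_0$. At $0$ we have
$\hess_{g_0}\Theta^l=0$, and $\Delta_{g_0}\Theta^l=O(|a|^2)$ by
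\eqref{eq_gauge}. These two facts and the smooth Bochner formula give
\eqref{eq_g}. The map $\Phi=\Theta\circ u$ satisfies
\[
G_\Phi-g^{-1}\circ\Phi=o_1(r^2),\qquad
\Delta\Phi=G^{ij}(\partial_{ij}\Theta)\circ u=o_2(r).
\]

Let $v$ be harmonic on $B_{8r}(x)$ with $v-\Phi\in W^{1,2}_0$. Testing with
$v-\Phi$ and using the Poincar\'e inequality,
\[
\fint_{B_{8r}(x)}\big(|\nabla(v-\Phi)|^2+r^{-2}|v-\Phi|^2\big)\,d\m
\leq Cr^2\fint_{B_{8r}(x)}|\Delta\Phi|^2\,d\m=o(r^4).
\]
Hence $G_v-G_\Phi=o_1(r^2)$. By \eqref{eq_bochner} and \eqref{eq_sub}, $v$ is
uniformly Lipschitz on $B_{2r}(x)$, and so $\sup_{B_r(x)}|v-\Phi|=o(r)$. This
remains true after subtracting $v(x)$ from $v$. Since $|Dg|\leq Cr$ on
$\BB_{Cr}$, we get $g^{-1}\circ v-g^{-1}\circ\Phi=o(r^2)$ uniformly on $B_r(x)$.
This proves \eqref{eq_chart}.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_second})]
Let $x$ and $g$ be as in Lemma \ref{lem_chart}, and let $v$ be the map defined
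on $B_{4\Lambda r}(x)$. We apply Theorem \ref{th_linear} at scale $4r$, with
$\delta=Cr^2$. It shows that $v$ is injective on $B_{4r}(x)$, that
$v(B_{4r}(x))\supset\BB_{3r}$, and that
\begin{equation}\label{eq_rough}
\big|d(y,z)-|v(y)-v(z)|\big|\leq Cr^3\qquad\text{on }B_{4r}(x).
\end{equation}
Let $v_r$ be the restriction of $v$ to $B_r(x)$. Its image contains
$B^g_{r/2}(0)$ by \eqref{eq_rough}.

To improve $Cr^3$ to $o(r^3)$, fix $\eta\in(0,1)$. In what follows $C$ does not
depend on $\eta$. For $y\in B_{4r}(x)$ put $A=g(v(y))^{1/2}$. On
$B_{\Lambda\eta r}(y)$ the oscillation of $g^{-1}\circ v$ is at most
$C\eta r^2$. So, by \eqref{eq_chart} and doubling, for $r$ small in terms of
$\eta$ and uniformly in $y$,
\[
\fint_{B_{\Lambda\eta r}(y)}|G_{Av}-I|\,d\m\leq C\eta r^2.
\]
Theorem \ref{th_linear}, at scale $\eta r$, shows that $d(y,z)$ is within
$C\eta^2r^3$ of $|A(v(y)-v(z))|$ for $z\in B_{\eta r}(y)$. The same is true of
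$d_g(v(y),v(z))$, since $|Dg|\leq Cr$ on $\BB_{Cr}$. Therefore
\begin{equation}\label{eq_local}
|d(y,z)-d_g(v(y),v(z))|\leq C\eta^2r^3
\qquad\text{if }y\in B_{4r}(x),\ d(y,z)<\eta r.
\end{equation}

Now let $y,z\in B_r(x)$. A minimizing geodesic from $y$ to $z$ stays in
$B_{2r}(x)$. Cut it into at most $C/\eta$ pieces shorter than $\eta r$, and add
up \eqref{eq_local}. This gives $d_g(v(y),v(z))\leq d(y,z)+C\eta r^3$.
Conversely, a minimizing $g$-geodesic from $v(y)$ to $v(z)$ stays in
$\BB_{3r}$. Cut it into at most $C/\eta$ pieces shorter than $\eta r/2$. By
\eqref{eq_rough}, the preimages in $B_{4r}(x)$ of consecutive division points
are at distance less than $\eta r$. So \eqref{eq_local} gives
$d(y,z)\leq d_g(v(y),v(z))+C\eta r^3$. As $\eta$ is arbitrary,
\eqref{eq_second} follows.

For the Ricci bound, let $q$ be the quadratic Taylor term of $g^{-1}(\xi,\xi)$,
where $|\xi|=1$. Let $0\leq\varphi\in C_c^\infty(\BB_{1/2})$, and put
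$\psi=\varphi(v/r)$ on $B_r(x)$. By \eqref{eq_bochner},
\[
\int(G_v(\xi,\xi)-1)\,\Delta\psi\,d\m\geq2K\int G_v(\xi,\xi)\,\psi\,d\m.
\]
Divide by $r^n$ and let $r\to0$. Using \eqref{eq_chart} and (D), we obtain
$\int q\,\Delta_0\varphi\geq2K\int\varphi$. So $\Delta_0q\geq2K$, and
$\ric_g(\xi,\xi)\geq K$ at $0$ by \eqref{eq_g}.

For uniqueness, let $(g,v_r)$ and $(g',v_r')$ both satisfy the conclusion. Write
both metrics in normal coordinates, and let $R,R'$ be their curvature tensors at
$0$. Recall that in such coordinates
\begin{equation}\label{eq_normal}
d_g(a,b)^2=|a-b|^2-\tfrac13R(a,b,b,a)+O(|a|^5+|b|^5).
\end{equation}
Put $\psi_r(a)=r^{-1}v_r'(v_r^{-1}(ra))$ for $|a|\leq\frac14$. By
\eqref{eq_second}, \eqref{eq_normal} and polarization,
\[
\langle\psi_ra,\psi_rb\rangle+\tfrac{r^2}6R'(\psi_ra,\psi_rb,\psi_rb,\psi_ra)
=\langle a,b\rangle+\tfrac{r^2}6R(a,b,b,a)+o(r^2).
\]
In particular $\psi_r=A_r+O(r^2)$ for some $A_r\in O(n)$. Sum the identity over
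the four pairs $(\pm a,\pm b)$. The scalar products contribute $O(r^4)$ on the
left and $0$ on the right. So $R'(Aa,Ab,Ab,Aa)=R(a,b,b,a)$ for any limit point
$A$ of $A_r$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_main})]
Let $x$, $g$ and $v$ be as in the last proof, with $r=4\e$. Put
$\scal_d(x)=\scal_g(0)$, which is at least $nK$. By \eqref{eq_second} there is
$\rho=o(\e^3)$ such that $v$ changes distances in $B_r(x)$ by less than $\rho$,
and
\[
\bar B^g_{\e-\rho}(0)\subset v(B_\e(x))\subset v(\bar B_\e(x))
\subset\bar B^g_{\e+\rho}(0).
\]
Hence
\[
\xt(\bar B^g_{\e-\rho}(0))-\rho\leq\xt(\bar B_\e(x))
\leq\xt(\bar B^g_{\e+\rho}(0))+\rho.
\]
The first expansion now follows from \eqref{eq_ver} for $g$. By
\eqref{eq_chart}, we have $\sqrt{\det G_v}\,\sqrt{\det g}\circ v=1+o_1(r^2)$. So
(D) gives $\m(B_\e(x))=\vol_g(v(B_\e(x)))+o(\e^{n+2})$, and the second expansion
follows from \eqref{eq_vol}.
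\end{proof}

\section{Local extent on perturbed tori}\label{sect_sharp}

For a function $\phi$ on the flat torus $\T^n=\R^n/\Z^n$, let
$g_\phi=e^{2\phi}g_{\rm flat}$. We denote by $\scal_\phi$ and $S^\phi_\e$ the
scalar curvature and the quotient $S_\e$ of this metric. Both examples are built
by adding small bumps along finer and finer grids.

Fix a smooth radial function $b\geq0$ on $\R^n$, supported in $\BB_{1/100}$, and
put $\mathcal I(b)=\int_0^\infty b(te_1)\,dt$. For $1/r\in\mathbb N$ define
\[
W_{b,r}(x)=r^2\sum_{z\in\Z^n}b(x/r-z),\qquad
E_r=\{x:\ r/8\leq\operatorname{dist}(x,r\Z^n)\leq r/4\},
\]
where $\operatorname{dist}$ is the flat distance.

\begin{lemma}\label{lem_bump}
Let $\phi$ be smooth, with $0\leq\phi\leq1$, and let $\phi'=\phi+W_{b,r}$. For
small $r$ and every $x\in E_r$ there are $\e,\e'\in[r/100,r]$ such that
\[
S^{\phi'}_{\e'}(x)=\scal_\phi(x)+o(1),\qquad
S^{\phi'}_{\e}(x)\leq\scal_\phi(x)-c\,\mathcal I(b)+o(1).
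\]
Here $c=c(n)>0$, and $o(1)\to0$ as $r\to0$, uniformly in $x$.
\end{lemma}

\begin{proof}
Let $d\leq d'$ be the distances of $g_\phi$ and $g_{\phi'}$. For $\e'=r/100$ the
ball of radius $3\e'$ about $x$ meets no bump. So the first assertion follows
from \eqref{eq_ver}, whose remainder is uniform on a closed manifold.

Let $z$ be the grid point closest to $x$, and put
$\beta=e^{\phi(x)}r^3\mathcal I(b)$. A curve from $z$ to a point $y$ outside the
bump at $z$ crosses all the spheres about $z$ inside that bump. Hence
\begin{equation}\label{eq_cross}
d'(z,y)\geq d(z,y)+\beta-o(r^3).
\end{equation}
Measuring the $g_\phi$-geodesic from $z$ to $x$ gives the opposite inequality
for $y=x$. So $\e:=d'(x,z)=d(x,z)+\beta+o(r^3)$.

Let $y_0,\dots,y_n$ be the images, under the exponential map of $g_\phi$ at $x$,
of the vertices of a regular simplex inscribed in the sphere of radius $\e$. We
choose them so that $z$ lies on the geodesic from $x$ to $y_0$. The unit vectors
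$\xi_i$ pointing to the vertices satisfy
$\sum_i\xi_i\otimes\xi_i=\frac{n+1}nI$. So \eqref{eq_normal} gives, as in
\cite{Ve},
\[
\binom{n+1}2^{-1}\sum_{i<j}d(y_i,y_j)
=\ell_n\e\Big(1-\frac{\scal_\phi(x)}{12n^2}\e^2+o(\e^2)\Big).
\]
For $i\geq1$ the geodesic from $x$ to $y_i$ makes an obtuse angle with the one
from $x$ to $z$, and it meets no bump. Thus $z,y_1,\dots,y_n$ lie in the closed
$d'$-ball of radius $\e$ about $x$. By the first variation formula,
\[
d(z,y_i)=d(y_0,y_i)-\tfrac12\ell_n\beta+o(r^3).
\]
Using \eqref{eq_cross} and $d'\geq d$, we see that the sum of the mutual
$d'$-distances of $z,y_1,\dots,y_n$ is at least
\[
\sum_{i<j}d(y_i,y_j)+n\big(1-\tfrac12\ell_n\big)\beta-o(r^3).
\]
Since $\ell_n<2$ and $\beta\geq\e^3\mathcal I(b)$, the second assertion follows.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_sharp})]
Put $\phi_0=0$, $r_0=1$ and $\phi_i=\phi_{i-1}+W_{b_i,r_i}$. The profile $b_i$
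is specified below. Once it is chosen, we take $r_i\leq r_{i-1}/2$ so small that
the terms $o(1)$ in Lemma \ref{lem_bump} are at most $4^{-i}$ in absolute value,
and $\|W_{b_i,r_i}\|_{C^1}\leq4^{-i}r_{i-1}^3$. Then $\phi_i$ converges in $C^1$
to a function $\phi$, with $0\leq\phi\leq1$ and
$0\leq\phi-\phi_i\leq4^{-i}r_i^3$.

The distances of $g_{\phi_i}$ and $g_\phi$ therefore satisfy
$d_i\leq d\leq(1+t_i)d_i$, with $t_i=2\cdot4^{-i}r_i^3$. Consequently
\[
\xt(\bar B^d_{\e'})\leq(1+t_i)\,\xt(\bar B^{d_i}_{\e'}),\qquad
\xt(\bar B^d_{(1+t_i)\e})\geq\xt(\bar B^{d_i}_\e).
\]
By Lemma \ref{lem_bump}, for $x\in E_{r_i}$ there are $\e,\e'\leq2r_i$ with
\begin{equation}\label{eq_gap}
\begin{aligned}
S^\phi_{\e'}(x)&\geq\scal_{\phi_{i-1}}(x)-C4^{-i},\\
S^\phi_{\e}(x)&\leq\scal_{\phi_{i-1}}(x)-c\,\mathcal I(b_i)+C4^{-i},
\end{aligned}
\end{equation}
where $C$ depends only on $n$. For every measurable set $A$, the measure of
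$A\cap E_r$ tends to a fixed positive multiple of that of $A$ as $r\to0$. Hence
almost every $x$ lies in infinitely many of the sets $E_{r_i}$.

(i) Take $b_i=2^{-i}b$ with a fixed $b\neq0$, and require also that
$\omega\leq4^{-i}$ on $(0,2r_i]$. Then $\phi_i\to\phi$ in $C^2$, so Theorem
\ref{th_main} applies to $g_\phi$. By \eqref{eq_gap},
$S^\phi_{\e'}(x)-S^\phi_\e(x)\geq c\,2^{-i}\mathcal I(b)-C4^{-i}$ on $E_{r_i}$.
This proves (i).

(ii) Let $\chi\geq0$ be a smooth radial cut-off function, supported in
$\BB_{1/100}$ and equal to $1$ near $0$. Take
\[
b_i(y)=2^{-i}\chi(y)\,(|y|^2+\rho_i^2)^{\frac{2-n}2},\qquad0<\rho_i\leq1.
\]
The last factor is superharmonic, so $\Delta_0b_i\leq C2^{-i}$ whatever $\rho_i$
is. Since $n\geq3$, $\mathcal I(b_i)\to\infty$ as $\rho_i\to0$. Choose $\rho_i$
so that $c\,\mathcal I(b_i)\geq i+\sup|\scal_{\phi_{i-1}}|$. Then
\eqref{eq_gap} gives $\liminf_{\e\to0}S_\e^\phi=-\infty$ almost everywhere.

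It remains to check the curvature bound. Endow $(\T^n,g_{\phi_i})$ with the
measure $e^{2\phi_i}dx=e^{-(n-2)\phi_i}d\vol_{g_{\phi_i}}$. This is a time change
of the flat torus, as in \cite{HS}. By the conformal change formulas, its
$N$-Bakry--\'Emery Ricci tensor is
\[
-(\Delta_0\phi_i)\,g_{\rm flat}-\frac{(n-2)(N-2)}{N-n}\,d\phi_i\otimes d\phi_i.
\]
We have $\Delta_0\phi_i\leq C$, $|d\phi_i|\leq C$ and $0\leq\phi_i\leq1$. So these
spaces are $\RCD(K,N)$ for one and the same $K$. By the stability of this
condition \cite{GMS}, so is their limit $(\T^n,g_\phi,e^{2\phi}dx)$.
\end{proof}

\begin{thebibliography}{GMS}

\bibitem[AK]{AK} L. Ambrosio, B. Kirchheim, \emph{Rectifiable sets in metric and
Banach spaces}, Math. Ann. 318 (2000).

\bibitem[BM]{BM} M. Biroli, U. Mosco, \emph{A Saint-Venant type principle for
Dirichlet forms on discontinuous media}, Ann. Mat. Pura Appl. 169 (1995).

\bibitem[BNS]{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and
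stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).

\bibitem[CZ]{CZ} A. P. Calder\'on, A. Zygmund, \emph{Local properties of
solutions of elliptic partial differential equations}, Studia Math. 20 (1961).

\bibitem[Ch]{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on
metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem[CC]{CC} J. Cheeger, T. H. Colding, \emph{Lower bounds on Ricci curvature
and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CJN]{CJN} J. Cheeger, W. Jiang, A. Naber, \emph{Rectifiability of
singular sets of noncollapsed limit spaces with Ricci curvature bounded below},
Ann. of Math. 193 (2021).

\bibitem[DPG]{DPG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with
Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem[FHS]{FHS} M. Flaim, E. Hupp, K.-T. Sturm, \emph{Gaussian volume
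functional, integral scalar curvature, and minimal super-Ricci flows},
arXiv:2603.18942.

\bibitem[Gi1]{Gi1} N. Gigli, \emph{Nonsmooth differential geometry: an approach
tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math.
Soc. 251 (2018).

\bibitem[Gi2]{Gi2} N. Gigli, \emph{Riemann curvature tensor on RCD spaces and
possible applications}, arXiv:1902.02282.

\bibitem[GMS]{GMS} N. Gigli, A. Mondino, G. Savar\'e, \emph{Convergence of
pointed non-compact metric measure spaces and stability of Ricci curvature
bounds and heat flows}, Proc. Lond. Math. Soc. 111 (2015).

\bibitem[Gr]{Gray} A. Gray, \emph{The volume of a small geodesic ball of a
Riemannian manifold}, Michigan Math. J. 20 (1973).

\bibitem[GM]{GM} K. Grove, S. Markvorsen, \emph{New extremal problems for the
Riemannian recognition program via Alexandrov geometry}, J. Amer. Math. Soc. 8
(1995).

\bibitem[HK]{HK} P. Haj\l asz, P. Koskela, \emph{Sobolev met Poincar\'e}, Mem.
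Amer. Math. Soc. 145 (2000).

\bibitem[HS]{HS} B.-X. Han, K.-T. Sturm, \emph{Curvature-dimension conditions
under time change}, Ann. Mat. Pura Appl. 201 (2022).

\bibitem[HP]{HP} S. Honda, Y. Peng, \emph{A note on the topological stability
theorem from RCD spaces to Riemannian manifolds}, arXiv:2202.06500.

\bibitem[HHL]{HHL} X. Hu, Z. Huang, Y. Liu, \emph{Scalar curvature distribution,
collapse and mixed tangent cones under lower Ricci bounds}, arXiv:2612.27162.

\bibitem[Ji]{Ji} R. Jiang, \emph{Cheeger-harmonic functions in metric measure
spaces revisited}, J. Funct. Anal. 266 (2014).

\bibitem[KLP]{KLP} V. Kapovitch, A. Lytchak, A. Petrunin, \emph{Metric-measure
boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23 (2021).

\bibitem[LP]{LP} N. Lebedeva, A. Petrunin, \emph{Curvature tensor of smoothable
Alexandrov spaces}, arXiv:2202.13420.

\bibitem[MN]{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure
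spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem[OAI]{OAI} OpenAI, \emph{Bi-Lipschitz coordinates at regular points of
noncollapsed RCD spaces}, preprint, September 2026, github.com/openai/math.

\bibitem[OS]{OS} Y. Otsu, T. Shioya, \emph{The Riemannian structure of
Alexandrov spaces}, J. Differential Geom. 39 (1994).

\bibitem[OSS]{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, \emph{A dimension-free
weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$},
arXiv:2608.18068.

\bibitem[Per]{Per} G. Perelman, \emph{DC structure on Alexandrov space},
preprint, 1994.

\bibitem[Pet]{Pet} A. Petrunin, \emph{Alexandrov meets Lott--Villani--Sturm},
M\"unster J. Math. 4 (2011).

\bibitem[Ra]{Ra} T. Rajala, \emph{Local Poincar\'e inequalities from stable
curvature conditions on metric spaces}, Calc. Var. Partial Differential
Equations 44 (2012).

\bibitem[Ve]{Ve} G. Veronelli, \emph{Scalar curvature via local extent}, Anal.
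Geom. Metr. Spaces 6 (2018), 146--164; arXiv:1710.07178.

\bibitem[ZZ]{ZZ} H.-C. Zhang, X.-P. Zhu, \emph{Ricci curvature on Alexandrov
spaces and rigidity theorems}, Comm. Anal. Geom. 18 (2010).

\end{thebibliography}

\end{document}
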